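\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem*{Theorem}{Theorem}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
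\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Perf}{Perf}

\begin{document}

\title{On the Chow motive of varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a projective deformation of the Hilbert scheme of $n$ points on a K3
surface. We prove that the rational Chow motive of $Y$ is generated by a summand
of the motive of a surface, with realization $H^2(Y)$, if $n-1$ is a square or
twice a square, and for every $n$ if the Picard number is at least three. For all
$Y$, the tensor category generated by the Chow motive depends only on the
transcendental Hodge structure with its quadratic form.
\end{abstract}

\maketitle

By a variety of $K3^{[n]}$-type we mean a complex projective irreducible
symplectic variety $Y$ which deforms to the Hilbert scheme of $n\ge2$ points on a
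K3 surface. The Beauville--Bogomolov form splits $H^2(Y,\QQ)$ into
$\NS(Y)_\QQ$ and the transcendental part $T(Y)$. Schlickewei \cite{Sch} proved that
the Andr\'e motive of $Y$ is generated by its part of degree two. Floccari, Fu and
Zhang \cite[\S1.3]{FFZ} have proposed that this should hold in every category of
motives.

This note treats the finest of these categories, that of Chow motives with
rational coefficients. Write $\h(Y)$ for the Chow motive of $Y$, and
$\langle M\rangle$ for the category generated by a Chow motive $M$ under sums,
summands, tensor products, duals and Tate twists. Surfaces are smooth and
projective, but need not be connected. Put
\[
\Lambda(Y):=\NS(Y)_\QQ\oplus\langle 2n-2\rangle ,
\]
a rational quadratic space with two positive directions.

\begin{Theorem}
Let $Y$ be a variety of $K3^{[n]}$-type.

a) Assume that $\Lambda(Y)$ represents $2$ or $4$. Then there are a surface
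$\Sigma$ and a direct summand $\h^2$ of $\h^2(\Sigma)$, with Hodge realization
$H^2(Y,\QQ)$, such that
\[
\langle\h(Y)\rangle=\langle\h^2\rangle .
\]

b) The assumption holds for all $Y$ if $n-1$ is a square or twice a square, that
is for $n=2,3,5,9,10,17,19,\ldots$ For arbitrary $n$ it holds if $Y$ has Picard
number at least three, or carries a divisor of square $2j^2$ or $4j^2$, $j\neq0$.

c) With no assumption on $\Lambda(Y)$, let $Y'$ be of $K3^{[m]}$-type for some
$m\ge2$, with $T(Y')$ Hodge isometric to $T(Y)$. Then
$\langle\h(Y)\rangle=\langle\h(Y')\rangle$.
\end{Theorem}

Thus a) covers all fourfolds and sixfolds of $K3^{[n]}$-type, and infinitely many
locally complete families in each even dimension $\ge4$. By c), whether $\h(Y)$ is
finite-dimensional, or of Abelian type, depends only on $T(Y)$. We expect a) to
hold without its assumption, but have not proved this; the first open case is $n=4$
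with Picard number at most two. Nor do we prove that $\h^2$ is of Abelian type.

Schlickewei's theorem was extended to the other known deformation types by
Soldatenkov \cite{So} and in \cite{FFZ}. The strongest earlier result valid for all
$Y$ is due to Floccari and Fu \cite[Thm.\ 4.2]{FF}, who show that the
\emph{homological} motive of $Y$ is generated in degree two. Maulik, Shen and Yin
\cite[Thm.\ 0.8]{MSY} show that for fixed $n$ the homological motive is determined
by the Hodge isometry class of $H^2(Y,\QQ)$. Such statements do not lift formally
to rational equivalence, because homologically trivial correspondences are not known
to be nilpotent. For Chow motives, generation was known when $Y$ has a special
description: by B\"ulles \cite{Bu} for moduli spaces on twisted K3 surfaces, and by
\cite{FFZ} for moduli spaces attached to cubic fourfolds. In both cases
$\Lambda(Y)$ represents $2$.

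Our proof uses a noncommutative K3 surface $\cC$ attached to $Y$, an idea of
Markman and Mehrotra \cite{MM}. We compare $\Sym^n\cC$ with a twisted derived
category of $Y$; for equivalences of this kind in special cases see \cite{BH},
\cite{Z}. The new point is that the comparison can be made by the plain tensor
power of the universal functor, with an error term which we determine. Being
multiplicative, this functor lets us control the support of cycles.

\vspace{2ex}

Section \ref{Motives} recalls what we need about motives. In Section
\ref{Markman} we collect results of Markman and others and deform Markman's
complexes. The category $\cC$ is constructed in Section \ref{K3cat}, and its motive
is studied in Section \ref{Powers}. The Theorem is proved in Section \ref{Proof}.

\section{Chow motives}\label{Motives}

Let $k$ be algebraically closed of characteristic zero. A \emph{kernel} between
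smooth, proper dg categories over $k$ is a perfect bimodule. We write kernels as
functors, and all morphisms between them are morphisms of kernels. The kernels
between two such categories form a Krull--Schmidt category. A kernel $F$ has
adjoints $F^L$ and $F^R$. If the Serre functors of source and target are $[a]$ and
$[b]$, then $F^L\simeq F^R[b-a]$. We put $\Pi_j:=\bigoplus_{i=0}^jk[-2i]$.

The category of \emph{noncommutative motives} is the idempotent completion of the
category which has an object $U(\cA)$ for each smooth, proper $\cA$, and whose
morphisms are the rational Grothendieck groups of kernels. It is rigid, with
$U(\cA)^\vee=U(\cA^{\mathrm{op}})$. For varieties, the Mukai vector identifies
$\Hom(U(X),U(Y))$ with $\CH^*(X\times Y)_\QQ$. So $U$ extends to Chow motives, and
\begin{equation}\label{orbit}
\Hom(U(M),U(M'))=\bigoplus_i\Hom(M,M'(i)),
\end{equation}
see \cite{T}. In particular, $M'\in\langle M\rangle$ if $U(M')$ is a summand of
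$U(M)$.

Twisted sheaves are sheaves of a fixed weight on a $\mu_r$-gerbe $\alpha$ over $Y$.
The gerbe has the same rational Chow ring as $Y$, so they have a multiplicative
Chern character in $\CH^*(Y)_\QQ$. Tensoring with a twisted vector bundle $P$ is
invertible on rational $K$-theory, since $[P\otimes P^\vee]$ is a unit. Hence the
Mukai vector identifies the motive of each twisted category $D(Y,\alpha^j)$ with
$U(Y)$.

Let $\II$ be the two-sided ideal of morphisms which factor through $U(\Sigma)$ for
some surface $\Sigma$. It is stable under transposition, and contains all morphisms
which factor through curves or points. It also contains the multiplication on
$U(Y)$ by any cycle whose components have dimension $\le2$, as one sees by
resolving these components.

\begin{Lem}\label{lift}
Let $Y$ be a smooth, projective complex variety without odd cohomology, and let
$e\in\End(U(Y))$ be an idempotent in $\II$. Then the image of $e$ is isomorphic to
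$U(\mathfrak n)$ for a summand $\mathfrak n$ of $\h^2(\Sigma)$, for some surface
$\Sigma$.
\end{Lem}

\begin{proof}
The image is a summand of $U(\Sigma_0)$ for a surface $\Sigma_0$. Let $\Sigma$ be
the blow-up of two points on each component, and let $M_i=\h^i(\Sigma)$, $i=1,2$,
be Murre's summands \cite{Mu}. Since $\h^3\simeq\h^1(-1)$, we have
$U(\Sigma_0)\simeq U(M)$ with $M=M_1^{\oplus2}\oplus M_2$.

Give $\Hom(M_i,M_j(l))\simeq\CH^{i+l}(M_i\otimes M_j)$ the degree $i-j+2l$. By
(\ref{orbit}) this is a finite grading of the ring $\End(U(M))$. If the degree is
negative, then $p=i+l$ satisfies $2p<i+j\le4$. So $p\le1$, and the effective motive
$M_i\otimes M_j$ has no cohomology in degrees $\le2p$. Its $\CH^p$ therefore
vanishes. Thus the elements of positive degree form a nilpotent ideal, and every
idempotent is conjugate to its part of degree zero. The latter is an idempotent of
$M_1^{\oplus2}$ plus one of $M_2$. In our case the first acts as zero on $H^1$,
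hence is zero.
\end{proof}

\section{Markman's complexes}\label{Markman}

Let $S$ be a projective K3 surface with rational Mukai lattice $\widetilde H$, and
let $X=S^{[n]}$. Write $H^2(X,\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta$, where $2\delta$ is
the exceptional divisor. The universal ideal sheaf $I$ defines
\[
\Phi:D(S)\to D(X),\qquad \Phi(E)_Z=R\Gamma(S,I_Z\otimes E).
\]
Put $v=(1,0,1-n)$ and $\beta=\delta/(2n-2)$. Let $u:\widetilde H\to H^*(X,\QQ)$ be
the cohomological transform of $\Phi$, multiplied by $e^\beta$. For $a=(r,c,s)$,
the component of $u(a)$ in degree $0$ is $-\langle v,a\rangle$, and that in degree
$2$ is
\[
\theta(a)=-c+r\delta-\langle v,a\rangle\beta .
\]
So $\theta(v)=0$, and $\theta:v^\perp\to H^2(X,\QQ)$ is an isometry.

Let $Y$ be a deformation of $X$. We call an $(\alpha^{-1},\alpha)$-twisted perfect
complex $\FF$ on $Y\times Y$ a \emph{Markman complex} if it has the following
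properties.
\begin{itemize}
\item Off the diagonal $\Delta$ it is $\EE[1]$, with $\EE$ locally free of rank
$2n-2$.
\item Locally along $\Delta$ it is a complex $\OO\to\OO^{2n}\to\OO$ in degrees
$-2,-1,0$, and the entries of each map generate the ideal of $\Delta$. Moreover
$\mathcal H^0(\FF)\simeq\OO_\Delta$.
\item The class $c_{2n}(\FF[1])$ is homologous to $\Delta$.
\end{itemize}

\begin{Thm}[Addington, Markman]\label{Hilb}
i) $\Phi^R\Phi\simeq\id\otimes\Pi_{n-1}$.

ii) $\FF=\Phi\Phi^R$ is a Markman complex.

iii) Let $Y$ be a deformation of $X$ with period $\theta(\omega)$, where
$\omega\in v^\perp_\CC$. Give $\widetilde H$ the Hodge structure with period
$\omega$. Then $u:\widetilde H\to H^*(Y,\QQ)$ preserves the grading by $p-q$.
\end{Thm}

Item i) is \cite[Thm.\ 3.1]{Ad}, and ii) is \cite[Thm.\ 1]{M1} with its proof. For
iii), $u$ is equivariant under a subgroup of finite index of the monodromy group
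\cite[Thms.\ 1.6 and 3.10]{M2}. Hence it is equivariant under Verbitsky's action of
$\mathfrak{so}(H^2)$, see \cite[\S4]{M2}, and this Lie algebra contains the Weil
operator of $Y$.

Small deformations of Markman complexes, along deformations of $Y$, are Markman
complexes. Indeed, the zero schemes of the two maps are flat deformations of
$\Delta$. They equal the diagonal because $H^0(T_Y)=0$, and the line bundle
$\mathcal H^0(\FF)$ stays trivial. Also, $c_{2n-1}(\FF[1])$ vanishes, being
supported on $\Delta$. So $c_{2n}(\FF[1])$ does not change when $\ch(\FF)$ is
multiplied by the exponential of a divisor class.

The next lemma is B\"ulles' argument \cite{Bu}.

\begin{Lem}\label{diag}
If the class of a Markman complex on $Y\times Y$ factors through $U(M)$, then
$\h(Y)\in\langle M\rangle$.
\end{Lem}

\begin{proof}
The Chow class $c_{2n}(\FF[1])$ vanishes off $\Delta$, so it equals $\Delta$. Hence
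$\Delta$ is a polynomial in the $\ch_i(\FF)$. By (\ref{orbit}) each of these
factors through a sum of Tate twists of $M$. If two correspondences factor through
$M'$ and $M''$, their intersection product factors through a twist of
$M'\otimes M''$.
\end{proof}

We use two further results.

\begin{Thm}[Markman; Kapustka--Kapustka]\label{isogeny}
If $Y$ and $Y'$ are of $K3^{[n]}$-type for the same $n$, and $H^2(Y,\QQ)$ is Hodge
isometric to $H^2(Y',\QQ)$, then $U(Y)\simeq U(Y')$. In particular
$\langle\h(Y)\rangle=\langle\h(Y')\rangle$.
\end{Thm}

Indeed, the proof of \cite[Thm.\ 1.1]{M3} joins $Y$ to $Y'$ by a chain of
birational maps and twisted hyperholomorphic bundles. These bundles are kernels of
twisted derived equivalences \cite{KK}, see also \cite[\S1]{MSYZ} and
\cite[\S1.2]{MSY}. Birational maps preserve the Chow motive \cite{R}.

\begin{Thm}[Buchweitz--Flenner, Pridham, Perry; see \cite{P}, Thm.\ 1.1]
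\label{semireg}
Let $\mathcal Z\to B$ be a smooth, projective family over a smooth complex variety.
Let $E$ be a semiregular perfect complex on $\mathcal Z_0$ with
$\Ext^{<0}(E,E)=0$. Let $b$ be a rational divisor class such that $\ch(E)e^b$
remains Hodge along $B$. Then $E$ extends over an \'etale neighbourhood of $0$ to a
perfect complex, twisted by the gerbe which $b$ defines, with Chern character
$\ch(E)e^b$.
\end{Thm}

\vspace{1ex}
Now fix $m\ge2$ and an integer $0\le\ell\le\min(n,m)-2$. Put $d=n+m-2-\ell$, and
let $S$ carry a primitive polarization $H$ with $H^2=2d$. Let $X'=S^{[m]}$, with
$\Phi',\delta',\beta'$ as above, and define
\[
\Psi:D(S)\to D(X'),\qquad \Psi(E)_W=\RHom(I_W\otimes H,E).
\]
The vector $w=(1,H,d+1-m)$ satisfies $w^2=2m-2$ and $\langle v,w\rangle=\ell$.
Since $\Psi(E)^\vee\simeq\Phi'(E^\vee\otimes H)[2]$, items i) and iii) of Theorem
\ref{Hilb} hold for $\Psi$, with $(m,w,-\beta')$ in place of $(n,v,\beta)$. Let
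$\theta'$ be the analogue of $\theta$. We get
\[
h:=-\theta(w)=H-\delta+\ell\beta,\qquad h':=\theta'(v)=H-\delta'+\ell\beta'.
\]
Put $\GG=\Phi\Psi^R$, a complex on $X'\times X$. Up to an even shift,
\begin{equation}\label{GG}
\GG\,\GG^R\simeq\FF\otimes\Pi_{m-1}.
\end{equation}

\begin{Lem}\label{ext}
The complexes $\FF$ and $\GG$ are semiregular, and their self-extensions lie in
even, non-negative degrees.
\end{Lem}

\begin{proof}
We treat $\GG$; for $\FF$, replace $\Psi$ by $\Phi$. By adjunction,
\[
\Ext^*(\GG,\GG)\simeq\Ext^*(\id,\Phi^R\Phi\,\Psi^R\Psi)
\simeq\HH^*(S)\otimes\Pi_{n-1}\otimes\Pi_{m-1}.
\]
This gives the second claim, and $\dim\Ext^2=24$. The composition of
$\HH^2(X'\times X)\to\Ext^2(\GG,\GG)$ with the semiregularity map is the action on
the Mukai vector of $\GG$, given by contraction \cite{BF}, \cite{CRV}. It suffices
to show that this is injective on the $24$-dimensional space
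$\HH^2(X)\oplus H^2(\OO_{X'})$.

Let $\phi,\psi$ be the cohomological transforms and $\psi^\dagger$ the adjoint of
$\psi$. Then $\phi$ is injective and $\psi^\dagger$ is surjective. Write $\sigma$
for the symplectic forms. Suppose that
\[
\xi\circ\phi\psi^\dagger=c\,\phi\psi^\dagger\circ\bar\sigma_{X'}
\]
with $\xi\in\HH^2(X)$ and $c\in\CC$. If $c\neq0$, multiplication by
$\bar\sigma_{X'}$ preserves $\ker\psi^\dagger$, hence also the image of $\psi$. But
$\bar\sigma_{X'}\psi(\bar\sigma_S)$ starts with a non-zero multiple of
$\bar\sigma_{X'}^2$, so it has $p-q=-4$ and is not in this image. Thus $c=0$, and
$\xi$ kills $\phi(\sigma_S)$, which starts with a non-zero multiple of $\sigma_X$.
The components of degree $0$, $2$ and $4$ show in turn that the parts of $\xi$ in
$H^0(\wedge^2T_X)$, $H^1(T_X)$ and $H^2(\OO_X)$ vanish.
\end{proof}

Let $\Omega$ be the period domain of $\{v,w\}^\perp\subset\widetilde H$. A point
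$\omega\in\Omega$ near the period of $S$ determines deformations $X_\omega$ and
$X'_\omega$, on which $h$ and $h'$ have type $(1,1)$. By Theorem \ref{Hilb} iii),
the classes
\begin{equation}\label{kappa}
\ch(\FF)\,e^{p_2^*\beta-p_1^*\beta}\quad\text{and}\quad\ch(\GG)\,e^{\beta'+\beta}
\end{equation}
remain Hodge.

Consider a germ in $\Omega$ cut out by a rational linear subspace, along which some
ample class on each of the two varieties keeps type $(1,1)$. Then the pairs
$(X_\omega,X'_\omega)$ over this germ come from projective families over a smooth
variety. To see this, take locally complete polarized families and pass to the locus
of Hodge classes over the product of their bases, which is algebraic \cite{CDK}. So
Theorem \ref{semireg} applies along such germs.

\begin{Prop}\label{link}
For all $\omega$ in some non-empty open subset of $\Omega$ we have
$\h(X_\omega)\in\langle\h(X'_\omega)\rangle$.
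\end{Prop}

\begin{proof}
Start with $\NS(S)=\ZZ H$. Then $H-\delta$ is nef, because $d\ge n$. For
$d\le2n-3$ this follows from \cite[Prop.\ 10.3]{BM}, by which the nef cone is
spanned by $H$ and $H-\frac{2d}{d+n}\delta$. For $d\ge2n-2$ it holds because $H$ is
$(n-1)$-very ample \cite{Kn}. So $h+\epsilon\delta$ is ample for small
$\epsilon>0$, and $h^2>0$. The same holds for $h'$. Since $h$ and $h'$ themselves
need not be ample, we deform in two steps.

The walls of the ample cone are orthogonal to integral $(1,1)$-classes of bounded
negative square \cite{BHT}, \cite{Mo}. Such hyperplanes are locally finite in the
space of positive three-planes. Hence, on a small deformation of $X$, the only wall
that can pass near $h$ is $a^\perp$, where $a$ spans
$(\QQ H+\QQ\delta)\cap h^\perp$, and only if $a$ has type $(1,1)$. Define $a'$ on
$X'$ likewise.

Move $(S,H)$ slightly, so that $S$ acquires a divisor class $D\neq0$ orthogonal to
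$H$. Put
\[
x=(0,D,1),\qquad g=\theta(x)=\beta-D,\qquad g'=-\theta'(x)=\beta'+D .
\]
As $D$ is orthogonal to $a$ and $a'$, the classes $h+\epsilon g$ and
$h'+\epsilon g'$ are ample for small $\epsilon>0$. Tensor the values of $\Phi$ and
$\Psi$ with the line bundles of class $D$. This replaces $\beta,\beta'$ in
(\ref{kappa}) by $g,g'$, which remain Hodge along $\Omega\cap x^\perp$. By Theorem
\ref{semireg} with $b=0$, the complexes $\FF$ and $\GG$ extend untwisted along this
germ.

At a general nearby point of the germ, $a$ and $a'$ are not of type $(1,1)$, so $h$
and $h'$ are ample. The conclusions of Lemma \ref{ext} still hold there, by
semicontinuity. From this point we extend $\FF$ and $\GG$, as twisted complexes,
along all of $\Omega$.

The isomorphism (\ref{GG}) extends to nearby fibres in both steps, since $\FF$ has
no odd self-extensions. So $[\FF_\omega]=\frac1m[\GG_\omega][\GG_\omega^R]$ factors
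through $U(X'_\omega)$, and Lemma \ref{diag} applies.
\end{proof}

\section{The K3 category of the generic fibre}\label{K3cat}

Take $\ell=0$, $m\ge n+2$ and $\NS(S)=\ZZ H$. Then $H$ is $n$-very ample \cite{Kn},
so $h=H-\delta$ is ample \cite{CG}. We obtain a projective family $\XX\to B$ over a
smooth, connected variety, with $\XX_0=X$ and with period map to $\Omega$ a local
isomorphism. After shrinking, $\FF$ extends to a family of Markman complexes. Let
$\alpha$ be its twist.

Put $R=\CC[[t]]$. Choose an arc $\operatorname{Spec}R\to B$ through $0$ which maps
the generic point to the generic point. Let $k$ be an algebraic closure of
$\CC((t))$ and let $Y=\XX_k$. From now on $\Phi_0$ denotes the functor of Section
\ref{Markman}.

\begin{Prop}\label{category}
There are a smooth, proper dg category $\cC$ over $k$ and a kernel
$\Phi:\cC\to D(Y,\alpha)$ with the following properties.

i) The Serre functor of $\cC$ is $[2]$, and $\HH^{<0}(\cC)=0$, $\HH^0(\cC)=k$.

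ii) $\Phi^R\Phi\simeq\id\otimes\Pi_{n-1}$ and $\Phi\Phi^R\simeq\FF_k$.

iii) There are objects $e,z\in\cC$ with
\[
\operatorname{rk}\Phi(e)=\chi(e,e)=2-2n,\qquad
\operatorname{rk}\Phi(z)=\chi(z,e)=0,\qquad \chi(z,z)\neq0 .
\]
\end{Prop}

\begin{proof}
\emph{A generator.} Embed $\XX_R$ in $\mathbb P^s_R$ and let $P$ be an
$\alpha$-twisted vector bundle. Then $V=\bigoplus_{j=j_0}^{j_0+s}P(-j)$ generates
the twisted perfect complexes. Since $\Phi_0$ is conservative, $G=\Phi_0^R(V_0)$
generates $D(S)$. Up to shift, $G$ is dual to $Rp_{S*}(I\otimes V_0^\vee)$, which
is a sheaf for $j_0\gg0$. So we may assume that $A_0=\RHom(G,G)$ has no negative
cohomology.

Put $\UU=\FF(V)$ and $E=\RHom(\UU,\UU)$. This is a dg algebra which is perfect over
$R$. As $\UU_0=\Phi_0(G)$, there is an algebra map $f_0:A_0\to E_0$. By Theorem
\ref{Hilb} i), its cone is the bimodule $M=\bigoplus_{i=1}^{n-1}A_0[-2i]$.

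\emph{Lifting $f_0$.} We use strictly unital $A_\infty$-models which are free of
finite rank. We lift the operations of $A_0$ and the morphism $f_0$ together, order
by order in $t$. Let $C_+$ denote normalized Hochschild cochains of arity $\ge1$.
At each order, the errors in the $A_\infty$-equations for the algebra and for the
morphism form a cocycle in
\[
C_+^3(A_0,A_0)\oplus C_+^2(A_0,E_0),
\]
the term of degree two of the cone of $f_{0*}$. Changing the lifts adds an arbitrary
coboundary. So the obstruction lies in $H^2C_+(A_0,M)$. Consider the exact sequence
\[
H^1(M)\to H^2C_+(A_0,M)\to\HH^2(A_0,M)\to H^2(M).
\]
The first term vanishes since $H^{<0}(A_0)=0$. The third is $\HH^0(A_0)=\CC$, which
injects into $H^0(A_0)=H^2(M)$. So there is no obstruction. After rectification we
get a dg algebra $A$, perfect over $R$, with a map $A\to E$ lifting $f_0$. It
defines a functor $\Phi$ on $\Perf(A)$ with $\Phi(A)=\UU$.

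\emph{Lifting isomorphisms.} Let $Q,Q'$ be $A$-bimodules which are perfect over
$R$. Then $\RHom(Q,Q')$ is derived $t$-complete, with reduction $\RHom(Q_0,Q_0')$.
So an isomorphism $Q_0\simeq Q_0'$ lifts if $\Ext^1(Q_0,Q_0')=0$. Since $\HH^*(S)$
is even, we get isomorphisms of bimodules
\begin{equation}\label{bimod}
A^*\simeq A[2],\qquad E\simeq A\otimes\Pi_{n-1},
\end{equation}
where $A^*$ is the $R$-linear dual.

\emph{Smoothness.} The map $\FF\to\OO_\Delta$ gives $\UU\to V$, hence a map of
modules $A\to\RHom(\UU,V)$. Modulo $t$ this is the adjunction isomorphism, up to a
scalar, so it is an isomorphism. By Serre duality,
$\RHom(V,\UU)\simeq A^*[-2n]\simeq A[2-2n]$. The diagonal of $\XX_R$ lies in the
thick subcategory generated by $V^\vee\boxtimes V$. Therefore the bimodule $E$ lies
in the thick subcategory generated by $A\otimes_RA$. By (\ref{bimod}) so does $A$,
that is, $A$ is smooth.

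Now $\Phi\Phi^R$ is a twisted perfect complex which lifts the rigid complex
$\FF_0$, so it is isomorphic to $\FF$. The Hochschild cochain complex of $A$ is
perfect over $R$, and its reduction has even cohomology. So $\HH^*(A)$ is free, with
the ranks of $\HH^*(S)$. This proves i) and ii) for $\cC=\Perf(A_k)$.

\emph{The two objects.} Put $e=\Phi^R(\OO_y)$ for a point $y$. Then
$\chi(a,e)=\operatorname{rk}\Phi(a)$ for all $a$, and
$\operatorname{rk}\Phi(e)=\operatorname{rk}\FF=2-2n$. Put $z=\Phi^R(\xi)$, where
$\ch(\xi)$ is a non-zero multiple of $h^{2n-1}$. The numbers in iii) depend only on
$h$ and on the cohomology class of $\ch(\FF)$. So we may compute them on the special
fibre, with $z$ replaced by the image $z_0\in\widetilde H$ of $h^{2n-1}$ under the
adjoint of $u$. By Fujiki's relation,
$\langle z_0,a\rangle=\pm\int h^{2n-1}\theta(a)$ is a non-zero multiple of
$\langle w,a\rangle$. Hence $z_0$ is a non-zero multiple of $w$. Finally
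$\langle v,w\rangle=0$ and $w^2\neq0$.
\end{proof}

\section{Symmetric powers}\label{Powers}

We keep the notation of Section \ref{K3cat}. The following is the main step.

\begin{Prop}\label{main}
If $n=2$ or $n=3$, the identity of $U(\cC)$ lies in $\II$.
\end{Prop}

Let $\cA=\Sym^n\cC=\Perf(A_k^{\otimes n}\rtimes\mathfrak S_n)$ and
$\cD=D(Y,\alpha^n)$. The complex $\UU^{\otimes n}$ defines a kernel
\[
K:\cA\to\cD,\qquad
K\Ind(E_1\boxtimes\cdots\boxtimes E_n)=\Phi(E_1)\otimes\cdots\otimes\Phi(E_n).
\]
Then $KK^R=(\FF^{\otimes n})_{\mathfrak S_n}=\Sym^n\FF$. Both categories have Serre
functor $[2n]$, so $K^L\simeq K^R$.

Serre duality in $\cC$ gives ${}^t\FF\simeq\FF^\vee[2]$. The line bundle
$(\det\FF)^{-1}$ extends $\det\EE$, and it is an exterior product because
$H^1(\OO_Y)=0$. Its restriction to $\Delta$ is self-dual, hence trivial. So it is
$\LL^{-1}\boxtimes\LL$ for an $\alpha^{2n-2}$-twisted line bundle $\LL$. Define
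$\bar K:\cB\to\cD$ by
\[
\cB=\Perf(k),\ \ \bar K(k)=\LL\quad(n=2),\qquad
\cB=\cC^{\mathrm{op}},\ \ \bar K(E)=\Phi(E)^\vee\otimes\LL\quad(n=3).
\]
In both cases
\begin{equation}\label{Kbar}
\bar K^R\bar K\simeq\id\otimes\Pi_2,\qquad\bar K^L\simeq\bar K^R[4].
\end{equation}
For $n=2$ the first formula computes $H^*(\OO_Y)$, and for $n=3$ it is the transpose
of Proposition \ref{category} ii). Put $Q=\bar K\bar K^R[2]$ and $N=\bar K^RK$.

\begin{Lem}\label{KKR}
$KK^R\simeq\id\oplus Q$.
\end{Lem}

\begin{proof}
The complex $P=\Sym^n\FF$ has Tor-amplitude in $[-2n,0]$. The complex
\[
Q\simeq\Sym^{n-2}(\FF^\vee[2])\otimes(\LL^{-1}\boxtimes\LL)[2]
\]
has Tor-amplitude in $[2-2n,-2]$. Off $\Delta$ they are isomorphic, because
$\wedge^n\EE\simeq\wedge^{n-2}\EE^\vee\otimes\det\EE$.

The complexes $P^\vee\otimes Q$, $Q^\vee\otimes P$ and $Q^\vee\otimes Q$ have
Tor-amplitude in degrees $\ge2-2n$. As $\Delta$ has codimension $2n$, their
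cohomology with support in $\Delta$ lies in degrees $\ge2$. So the isomorphism and
its inverse extend uniquely to $Y\times Y$, and they exhibit $Q$ as a summand of
$P$.

The complement is supported on $\Delta$ and has Tor-amplitude in $[-2n,0]$. By the
same estimate it is a sheaf in degree $0$. Hence it is
$\mathcal H^0(P)=\OO_\Delta$.
\end{proof}

Next we reverse the order of composition.

\begin{Lem}\label{KRK}
$[K^R][K]=\id+c\,[N^L][N]$ for some $c\in\QQ$.
\end{Lem}

\begin{proof}
1.) \emph{The identity is a summand of $K^RK$.} For a category with Serre functor
$[a]$ we have $\HH_i\simeq\HH^{a-i}$. So $\HH_2(\cC)=k$ and $\HH_{>2}(\cC)=0$. The
space $\HH_*(\cA)$ consists of the coinvariants of
$\bigoplus_{\tau\in\mathfrak S_n}\HH_*(\cC)^{\otimes l(\tau)}$, where $l(\tau)$ is
the number of cycles. Hence $\End(\id_\cA)\simeq\HH_{2n}(\cA)=k$.

Since $\HH_{2n}(\cB)=0$, Lemma \ref{KKR} shows that $KK^R$ acts as the identity on
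$\HH_{2n}(\cD)\neq0$. So $K^R$ acts non-trivially on this space. By the definition
of the action \cite[\S4]{CW}, the image of a class is a composition
\[
\id_\cA\to K^RK\simeq K^LK\to\id_\cA .
\]
Some such composition is therefore invertible, and $K^RK\simeq\id\oplus C$.

Compute $KK^RK$ and $K^RKK^RK$ in two ways and cancel common summands. This gives
\begin{equation}\label{C}
KC\simeq\bar KN[2],\qquad C\oplus C^2\simeq N^LN[2].
\end{equation}
Moreover, by Lemma \ref{KKR} and (\ref{Kbar}),
\begin{equation}\label{NNL}
NN^L=\bar K^RKK^R\bar K\simeq\id_\cB\otimes\big(\Pi_2\oplus\Pi_2^{\otimes2}[2]\big).
\end{equation}
In particular $[N][N^L]=12\,\id$, and $C\neq0$.

\vspace{1ex}
2.) \emph{$C$ is indecomposable.} By (\ref{Kbar}),
$\Ext^*(\bar K,\bar K)\simeq\HH^*(\cB)\otimes\Pi_2$. Both $\Hom(Q,\id)$ and
$\Hom(\id,Q)$ are isomorphic to $\Ext^{-2}(\bar K,\bar K)=0$. Also
$\End(Q)\simeq\Hom(\bar K,\bar K\otimes\Pi_2)=k$. By adjunction,
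$\End(K^RK)\simeq\End(KK^R)$ as vector spaces, and we have just seen that the
dimension is two. Hence $\End(C)=k$.

\vspace{1ex}
3.) \emph{If $J_1,J_2$ are indecomposable summands of $N$, then $J_1^LJ_2$ is
indecomposable.} By (\ref{NNL}), $J_1J_1^L$ is a sum of shifts of $\id_\cB$. So
horizontal composition
\[
\Ext^*(\id,J_1J_1^L)\otimes\Ext^*(J_2,J_2)\to\Ext^*(J_2,J_1J_1^LJ_2)
\]
is surjective. By adjunction, it is the map of graded algebras
\[
\Ext^*(J_1^L,J_1^L)\otimes\Ext^*(J_2,J_2)\to\Ext^*(J_1^LJ_2,J_1^LJ_2).
\]
Each factor on the left is finite-dimensional and local in degree zero, so it has a
nilpotent graded ideal of codimension one. The same then holds on the right, which
proves the claim.

\vspace{1ex}
4.) By (\ref{C}), 2.) and 3.), $C$ is a shift of some $J_1^LJ_2$. By (\ref{NNL}),
$NC$ is then a sum of shifts of $J_2$. On the other hand
$NC\simeq N\otimes\Pi_2[2]$, by (\ref{C}) and (\ref{Kbar}). So every indecomposable
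summand of $N$, including $J_1$, is a shift of $J_2$. Thus $[N]=\mu[J_2]$ and
$[N^L]=\mu[J_2^L]$ for an integer $\mu$, and $[C]=\pm[J_2^L][J_2]$. Finally
$\mu\neq0$, since $[N][N^L]\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
For $W\in\Sym^{n-1}\cC$ define $m_W:\cC\to\cA$ by $m_W(E)=\Ind(E\boxtimes W)$. Let
$y_W$ be the image of $W$ under the kernel $\UU^{\otimes(n-1)}$. Then
$Km_W=y_W\otimes\Phi$, and so
\[
m_W^RK^RKm_{W'}=\Phi^R\circ(y_W^\vee\otimes y_{W'}\otimes-)\circ\Phi .
\]
Suppose that the objects underlying $W$ and $W'$ are sums of exterior products. By
Mackey's formula, $\RHom(m_WE,m_{W'}E')$ is the sum of
$\RHom(W,W')\otimes\RHom(E,E')$ and of shifted terms
$\RHom(E,a)\otimes\RHom(a',E')$, with fixed $a,a'\in\cC$. The latter kernels factor
through a point. Hence $[m_W^R][m_{W'}]\equiv\chi(W,W')\,\id$ modulo $\II$.

Extend the notation linearly. Let $W,W'$ be combinations of such objects for which
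$\ch(y_W)$ and $\ch(y_{W'})$ vanish in codimension $<n-1$. Then
$\ch(y_W^\vee\otimes y_{W'})$ is a sum of cycles of dimension $\le2$, and
multiplication by it lies in $\II$. Lemma \ref{KRK} now gives
\begin{equation}\label{key}
\chi(W,W')\,\id_{U(\cC)}\equiv a_W\,b_{W'}\pmod\II ,
\end{equation}
where $a_W=-c\,[m_W^R][N^L]$ and $b_{W'}=[N][m_{W'}]:U(\cC)\to U(\cB)$.

\vspace{1ex}
Let $n=2$. We may take $W=W'=z$, since $\Phi(z)$ has rank zero. The right hand side
of (\ref{key}) factors through a point, and $\chi(z,z)\neq0$. This settles the case.

\vspace{1ex}
Let $n=3$. Denote by $(z\boxtimes z)^\pm$ the two linearizations, and put
\[
W_1=\Ind(z\boxtimes z),\qquad
W_2=2(z\boxtimes z)^+-2(z\boxtimes z)^-+\Ind(e\boxtimes z).
\]
With $\psi^2$ the Adams operation, we have $y_{W_1}=\Phi(z)^2$ and
$y_{W_2}=2\psi^2\Phi(z)+\Phi(e)\Phi(z)$. Both have rank zero and $c_1=0$, because
$\Phi(z)$ has rank $0$ and $\Phi(e)$ has rank $-4$.

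The class $(z\boxtimes z)^+-(z\boxtimes z)^-$ has square $2\chi(z,z)$ and is
orthogonal to induced classes. By Proposition \ref{category} iii),
\[
\chi(W_1,W_1)=2\chi(z,z)^2,\qquad\chi(W_1,W_2)=0,\qquad
\chi(W_2,W_2)=4\chi(z,z).
\]
Write $a_i,b_i$ for $a_{W_i},b_{W_i}$, and work modulo $\II$. By (\ref{key}),
$a_1b_1$ and $a_2b_2$ are non-zero multiples of the identity, and $a_1b_2=0$.

The morphism $b_1:U(\cC)\to U(\cC)^\vee$ is the class of the bimodule
\[
(E,E')\mapsto R\Gamma\big(Y,\Phi(E)\otimes\Phi(E')\otimes y_{W_1}\otimes\LL^{-1}\big),
\]
so it equals its transpose. Therefore the transpose of a left inverse of $b_1$ is a
right inverse. Thus $b_1$ is invertible, and so is $a_1$. Now $a_1b_2=0$ gives
$b_2=0$. Hence $a_2b_2=0$, and the identity vanishes modulo $\II$.
\end{proof}

For $n\ge4$ the error term in Lemma \ref{KKR} factors through
$\Sym^{n-2}\cC^{\mathrm{op}}$. Then $b_1$ is no longer a bilinear form on $U(\cC)$,
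and the last step fails. This is the reason for the assumption in a).

\section{Proof of the Theorem}\label{Proof}

Let $Y$ again be a complex variety of $K3^{[n]}$-type, and put
$\Lambda=\Lambda(Y)$. The Hodge structure $\widetilde H(Y)=T(Y)\oplus\Lambda$ is
isometric, as a quadratic space, to the rational Mukai lattice.

Call $v\in\Lambda$ \emph{admissible} if $v^2=2j-2$ for an integer $j\ge2$. By
Witt's theorem, the surjectivity of the period map and the projectivity criterion
\cite{H}, there is then a variety $Y_v$ of $K3^{[j]}$-type with $H^2(Y_v,\QQ)$
Hodge isometric to $v^\perp\subset\widetilde H(Y)$. By Theorem \ref{isogeny}, the
category $\mathcal T(v)=\langle\h(Y_v)\rangle$ does not depend on the choice of
$Y_v$.

Suppose that $v,w$ are admissible and that
\begin{equation}\label{adjacent}
\langle v,w\rangle\in\ZZ,\qquad0\le2\langle v,w\rangle<\min(v^2,w^2).
\end{equation}
By Witt's theorem we may identify $(\widetilde H(Y),v,w)$ with the corresponding
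triple of Section \ref{Markman}. The period of $Y$ becomes a point of $\Omega$. The
rational isometries of $\{v,w\}^\perp$ are dense in the real ones, which act
transitively on $\Omega$. Hence:
\begin{itemize}
\item[$(*)$] every non-empty open subset of $\Omega$ contains a period for which
$v^\perp$ and $w^\perp$ are Hodge isometric to $H^2(Y_v,\QQ)$ and $H^2(Y_w,\QQ)$.
\end{itemize}

\vspace{1ex}
\noindent c) By Witt cancellation, $Y$ and $Y'$ are both of the form $Y_v$. So we
must show that $\mathcal T(v)$ is independent of $v$. Under the condition
(\ref{adjacent}), Proposition \ref{link} and $(*)$ give
$\mathcal T(v)\subset\mathcal T(w)$. Equality follows by symmetry.

Every admissible $v$ is orthogonal to some admissible $w$. So $\mathcal T(v)$
depends only on the line $\QQ v$. Now let two rational lines span a positive
definite plane and meet at an angle in $(\pi/3,\pi/2]$. They contain vectors which
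satisfy (\ref{adjacent}): take sufficiently divisible ones of almost equal length.
So they give the same category.

Consequently, all rational lines near a given positive real line give the same
category, as one sees by comparing them with a fixed, almost orthogonal positive
line. The space of positive lines in $\Lambda_{\mathbb R}$ is connected, and the
rational ones are dense. This proves c).

\vspace{2ex}
\noindent a) Choose $v\in\Lambda$ with $v^2\in\{2,4\}$. The Hodge structures
$H^2(Y_v,\QQ)$ and $H^2(Y,\QQ)$ are isomorphic. So by c) we may assume that $Y=Y_v$
and $n\le3$. Choose an admissible $w\perp v$ with $w^2\ge2n+2$, and let $\XX\to B$
be the family of Section \ref{K3cat}.

By Propositions \ref{category} and \ref{main}, the class
$\frac1n[\FF_k]=\frac1n[\Phi][\Phi^R]$ is an idempotent in $\II$. The surface, the
correspondences and the rational equivalences which express this are defined over a
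variety dominating $B$. So $\frac1n[\FF_b]$ is an idempotent in $\II$ for all $b$
in a dense open subset of $B$. By $(*)$ and Theorem \ref{isogeny}, we may assume
that $Y=\XX_b$ for such a point.

By Lemma \ref{lift}, the image of this idempotent is $U(\mathfrak n)$ for a summand
$\mathfrak n$ of some $\h^2(\Sigma)$. Then $\mathfrak n\in\langle\h(Y)\rangle$ by
(\ref{orbit}), and $\h(Y)\in\langle\mathfrak n\rangle$ by Lemma \ref{diag}.

On cohomology the image of the idempotent is $u(\widetilde H)$, which projects
isomorphically onto $H^0(Y,\QQ)\oplus H^2(Y,\QQ)$. So the simple factors of the
realization of $\mathfrak n$ are, up to Tate twists, those of $H^0\oplus H^2$. As
this realization has weight two, it is $\QQ(-1)\oplus H^2(Y,\QQ)$. By the Lefschetz
theorem on $(1,1)$-classes, the inclusion of the first summand and the projection
onto it are algebraic. Hence $\mathfrak n\simeq\mathbf 1(-1)\oplus\h^2$, where
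$\h^2$ has realization $H^2(Y,\QQ)$, and
$\langle\h^2\rangle=\langle\mathfrak n\rangle=\langle\h(Y)\rangle$.

\vspace{2ex}
\noindent b) A vector of square $2j^2$ or $4j^2$ can be rescaled to have square $2$
or $4$. This applies to a divisor class as in the statement. It also applies to the
generator of $\langle2n-2\rangle$ if $n-1$ is a square or twice a square. If the
Picard number is at least three, then $\Lambda\oplus\langle-2\rangle$ is indefinite
of rank at least five. It is isotropic by Meyer's theorem, so $\Lambda$ represents
$2$. \qed

\end{document}
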